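\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}{Condition}
\renewcommand{\thecondition}{A\arabic{condition}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
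\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aff}{Aff}

\begin{document}

\title[Local limit theorem on solvable Lie groups]
{The local limit theorem for centered random walks\\ on solvable Lie groups of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the convolution powers of a centered, aperiodic, compactly supported probability measure $\mu$ on a simply connected solvable Lie group whose nonzero roots have nonzero real part. Neither symmetry nor a density is assumed, so $\mu$ may be finitely supported. For measures with a density, Varopoulos showed that the return probabilities decay polynomially if a certain cone is nonempty, and like $\exp(-cn^{1/3})$ otherwise. We prove the local limit theorem in the polynomial case: for an explicit exponent $p+D/2$, the measures $n^{p+D/2}\mu^{*n}$ converge vaguely to a nonzero Radon measure. The limit is expressed through the invariant measures of two critical affine recursions, and these recursions are recurrent if and only if $p\le 2$. When the cone is empty, we prove the upper bound $\exp(-cn^{1/3})$.
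\end{abstract}

\maketitle

\section{Introduction}

The local limit problem asks for the exact rate at which a random walk returns to a fixed compact set. Let $G$ be a Lie group, let $(g_n)_{n\ge1}$ be independent elements of $G$ with common law $\mu$, and put
\[
R_n=g_1g_2\cdots g_n .
\]
One looks for numbers $a_n>0$ and a nonzero Radon measure $m$ on $G$ such that
\begin{equation}\label{eq:LLT}
\lim_{n\to\infty}a_n\,\E f(R_n)=m(f),\qquad f\in C_c(G).
\end{equation}
On $\R^r$, Stone's theorem \cite{Sto65} gives \eqref{eq:LLT} with $a_n=n^{r/2}$ for every centered aperiodic law with a second moment. On noncommutative groups the problem was first treated for absolutely continuous laws; see Bougerol \cite{Bou81} for semisimple groups and Alexopoulos \cite{Ale02} for groups of polynomial growth. Singular laws are harder. Local limit theorems for them are known for Euclidean isometries \cite{Vrj15}, for the Heisenberg group \cite{Bre05,DH21} and, by the work of B\'enard and Breuillard \cite{BB23}, for all simply connected nilpotent Lie groups.

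This paper deals with solvable groups of exponential growth. Varopoulos \cite{Var96,Var20} found that they fall into two regimes, separated by the cone $\cC$ on which the real parts of all nonzero roots are negative. His results concern symmetric laws with a compactly supported continuous density. If $\cC$ is \emph{empty}, the return probabilities are of order $\exp(-cn^{1/3})$. If $\cC$ is \emph{nonempty}, they lie between two multiples of a power of $n$, whose exponent depends on $\mu$ and may be irrational. The second regime contains the affine group of the line and the solvable factors of Iwasawa decompositions.

In the polynomial regime the limit \eqref{eq:LLT} has been established only in special cases. Bougerol \cite{Bou83} obtained it for certain laws which come from semisimple groups. Le Page and Peign\'e \cite{LP97,LP99} obtained it on $\R^d\rtimes\R_+^*$, with $a_n=n^{3/2}$, and on the products of this group with a Euclidean space. Their laws satisfy absolute continuity or positivity hypotheses. As far as we know, \eqref{eq:LLT} was open for a general finitely supported law already on the affine group of the line, and for a general law with a density on the upper triangular subgroup of $\mathrm{SL}_3(\R)$.

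Our main result, Theorem \ref{thm:LLT}, proves \eqref{eq:LLT} throughout the polynomial regime, for every centered aperiodic law with compact support, on every simply connected solvable group whose nonzero roots have nonzero real part. Such a group splits as $G=N\rtimes H$ with $N$ and $H$ nilpotent, and we show that
\begin{equation}\label{eq:intro}
\lim_{n\to\infty}n^{p+D/2}\,\E f(R_n)=c_*\int_H\int_N\int_N f(zyw^{-1})\,\nu(dz)\,\check\nu(dw)\,dy .
\end{equation}
Here $D$ is the degree of growth of $H$, and $p$ is the exponent of Brownian motion killed outside $\cC$. The measures $\nu$ and $\check\nu$ are invariant for the actions of the walk and of the reversed walk on $N\simeq G/H$.

For the affine group of the line, this action is the critical recursion $X_n=A_nX_{n-1}+B_n$ with $\E\log A_1=0$. Its invariant Radon measure was constructed by Babillot, Bougerol and \'Elie \cite{BBE97}, and its logarithmic tail was determined by Buraczewski \cite{Bur07}. Matrix versions with positive or irreducible linear parts are studied in \cite{BPP21,ABP24,ABP26,GMX26}. In those works a single centered coordinate governs the recursion, which corresponds to $p=1$. In general several coordinates are critical at once. Theorem \ref{thm:boundary} shows that $\nu$ then grows like the $p$-th power of the logarithm, and that recurrence holds exactly when $p\le2$. The analogous threshold for the two-dimensional Lindley process is due to Peign\'e and Woess \cite{PW21}.

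Part of our argument resembles the method of Grama, Mentemeier and Xiao \cite{GMX26}. They compare the tail of the invariant measure with the underlying centered walk, stopped at a ladder epoch. The error in the comparison arises only when the walk is near the barrier, and a renewal estimate for the killed walk shows that it is summable. We make a similar comparison for return probabilities. Our walk is killed at the exit time from $\cC$, and Lemma \ref{lem:repulsion} controls its visits near the barrier.

Two further ingredients are needed. First, we have no positivity, so large terms may cancel. This is controlled in Lemma \ref{lem:anti} by exchanging adjacent increments, a device that we take from \cite{DH21} and combine with an argument of Littlewood--Offord type. Second, we need a local limit theorem on $H$ for the walk conditioned to stay in $\cC$. We deduce it in Proposition \ref{prop:CLLT} from \cite{BB23} and from the theorems of Denisov and Wachtel \cite{DW15,DW19}, following their way of cutting a path into a beginning, a middle and an end. The principle that only the two ends of a conditioned path contribute goes back at least to \cite{LP97}; see also \cite{ABKV12}.

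We do not treat groups with a nonzero purely imaginary root, such as the group of motions of the plane, nor laws with unbounded support. When $\cC$ is empty we prove only an upper bound.

Section \ref{sec:main} contains the notation, the assumptions and the precise statements. The estimates for the affine quotients of $G$ and for the killed walk are gathered in Section \ref{sec:prelim}, and the theorems are proved in Section \ref{sec:proofs}.

\section{Notation, assumptions and main results}\label{sec:main}

\subsection{Notation}
Let $G$ be a simply connected solvable real Lie group with Lie algebra $\fg$. The \emph{roots} of $G$ are the weights $\lambda:\fg\to\C$ of the adjoint representation on $\fg_\C$. They vanish on $[\fg,\fg]$, so we view them as linear forms on $\fa=\fg/[\fg,\fg]\simeq\R^r$. Let $\pi:G\to\fa$ be the abelianization map, and set
\[
\cC=\{x\in\fa:\ \re\lambda(x)<0\ \text{ for every root }\lambda\neq0\},\qquad S_n=\pi(R_n).
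\]

Fix a Cartan subalgebra $\fh$. Then $\fg=\fh\oplus\fm$, where $\fm_\C$ is the sum of the generalized weight spaces of $\fh$ for the nonzero roots. The subalgebra $\fn$ generated by $\fm$ is an ideal. It is contained in $[\fg,\fg]$, hence nilpotent.

Suppose that $\cC\neq\emptyset$. A sum of nonzero roots is then nonzero, so $\fn=\fm$. Thus $G=N\rtimes H$, where $N$ and $H$ are the simply connected nilpotent groups with Lie algebras $\fn$ and $\fh$, and $\fa=\fh/[\fh,\fh]$. Write $g_k=b_k\xi_k$ with $b_k\in N$ and $\xi_k\in H$. Then
\begin{equation}\label{eq:ZY}
R_n=Z_nY_n,\qquad Y_n=\xi_1\cdots\xi_n,\qquad Z_n=\prod_{k=1}^{n}Y_{k-1}b_kY_{k-1}^{-1},
\end{equation}
the product being ordered from left to right. The group $G$ acts on $N\simeq G/H$ by $(by)\cdot z=b\,yzy^{-1}$. The \emph{affine recursion} started at $z\in N$ is the Markov chain
\[
X_0^z=z,\qquad X_n^z=g_n\cdot X_{n-1}^z .
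\]
For each $n$, the variable $X_n^z$ has the same law as $R_n\cdot z$.

For $b\in N$ put $\|b\|=\|\log b\|$, for a fixed norm on $\fn$. For $y\in H$, let $|y|$ be the word length with respect to a compact symmetric neighborhood $U$ of the identity. We write $dy$ for a Haar measure on $H$, and
\[
D=\sum_{i\ge1}i\,\dim(\fh^i/\fh^{i+1}),
\]
where $(\fh^i)$ is the lower central series of $\fh$. A ball of radius $L\geq1$ in $H$ has volume comparable to $L^D$ \cite{Gui73}.

The image of $\mu$ under $g\mapsto g^{-1}$ is denoted by $\check\mu$, and objects attached to $\check\mu$ carry the same accent. The letters $c$ and $C$ stand for positive constants which may change from line to line.

\subsection{Assumptions}
The first condition concerns the group.

\begin{condition}\label{A1}
The group $G$ is not nilpotent, and $\re\lambda\neq0$ for every root $\lambda\neq0$.
\end{condition}

It holds for every non-nilpotent connected group of real upper triangular matrices, and more generally for every non-nilpotent solvable group whose exponential map is a diffeomorphism. The nilpotent case is covered by \cite{BB23}. The other conditions concern $\mu$.

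\begin{condition}\label{A2}
The support of $\mu$ is compact.
\end{condition}

\begin{condition}\label{A3}
The support of $\mu$ generates a dense subgroup of $G$, and $|\E e^{i\theta(S_1)}|<1$ for every nonzero real linear form $\theta$ on $\fa$.
\end{condition}

\begin{condition}\label{A4}
The walk is centered: $\E S_1=0$.
\end{condition}

These conditions pass from $\mu$ to $\check\mu$. By \ref{A3}, the covariance of $S_1$ is nondegenerate. We give $\fa$ the Euclidean norm $|\cdot|$ for which this covariance is the identity. If $\cC\ne\emptyset$, there is a homogeneous positive harmonic function on $\cC$ which vanishes on the boundary, and it is unique up to a factor. We denote its degree by $p$. Thus $p=1$ for a half-space, and $p=\pi/\vartheta$ for a planar wedge of angle $\vartheta$. The measures $\mu$ and $\check\mu$ have the same exponent $p$.

\subsection{Main results}

\begin{theorem}\label{thm:LLT}
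Assume \ref{A1}--\ref{A4} and $\cC\neq\emptyset$. There are a constant $c_*>0$ and nonzero Radon measures $\nu,\check\nu$ on $N$ such that, for every $f\in C_c(G)$,
\begin{equation}\label{eq:main}
\lim_{n\to\infty}n^{p+D/2}\,\E f(R_n)=c_*\int_H\int_N\int_N f(zyw^{-1})\,\nu(dz)\,\check\nu(dw)\,dy .
\end{equation}
The right-hand side defines a nonzero Radon measure on $G$.
\end{theorem}

For the affine group of the line, the exponent is $3/2$. For the upper triangular matrices in $\mathrm{SL}_d(\R)$ with positive diagonal, $\cC$ is a Weyl chamber and $D=d-1$. If the covariance is invariant under the Weyl group, then $p=d(d-1)/2$ and the exponent is $(d^2-1)/2$.

Condition \ref{A4} can be weakened to the requirement that $0$ be interior to the convex hull of $\pi(\supp\mu)$. Indeed, let $\theta$ minimize $\E e^{\theta(S_1)}$ and let $\kappa$ be the minimum. Then $\tilde\mu=\kappa^{-1}e^{\theta\circ\pi}\mu$ satisfies \ref{A2}--\ref{A4}, and $\mu^{*n}=\kappa^ne^{-\theta\circ\pi}\tilde\mu^{*n}$.

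The next theorem identifies $\nu$. The measure $\check\nu$ is obtained from $\check\mu$ in the same way.

\begin{theorem}\label{thm:boundary}
Assume \ref{A1}--\ref{A4} and $\cC\neq\emptyset$.
\begin{enumerate}
\item For every $f\in C_c(N)$, we have $n^{p/2}\,\E f(X_n^z)\to\nu(f)$, uniformly for $z$ in compact sets. The measure $\nu$ is invariant for the affine recursion.
\item There are $c,C>0$ such that, for all large $t$,
\[
c(\log t)^p\le\nu(\{b\in N:\|b\|\le t\})\le C(\log t)^p .
\]
The upper bound holds for every invariant Radon measure, with a constant depending on the measure.
\item If $p>2$, then $\|X_n^z\|\to\infty$ almost surely. If $p\le2$, then $(X_n^z)$ almost surely visits each open set of positive $\nu$-measure infinitely often. Both statements hold for all $z\in N$.
\end{enumerate}
\end{theorem}

As an example, take the recursion $X_n=A_nX_{n-1}+B_n$ in $\R^2$, where $A_n$ is diagonal with positive entries. If the logarithms of the two entries have correlation $\varrho$, then $p=\pi/\arccos(-\varrho)$. Each coordinate is recurrent, but the pair is recurrent if and only if $\varrho\ge0$.

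Finally, no polynomial normalization is possible in the other regime.

\begin{theorem}\label{thm:empty}
Assume \ref{A1}--\ref{A4} and $\cC=\emptyset$. For every compact set $K\subset G$ there are $c,C>0$ such that $\P(R_n\in K)\le Ce^{-cn^{1/3}}$ for all $n\geq1$.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

Conditions \ref{A1}--\ref{A4} are in force from now on. We first show that the walk is unlikely to return to a compact set once a root has been large along its path. We then study the walk killed outside $\cC$, first in $\fa$ and then in $H$.

\subsection{Affine quotients and an anti-concentration estimate}
Let $\Pi$ be the set of weights of $\fh$ on $(\fn/[\fn,\fn])_\C$. Since $\fm$ generates $\fn$, these weights are nonzero roots. Conversely, each nonzero root is a sum of at most $s$ elements of $\Pi$, where $s$ is the nilpotency class of $\fn$. Put
\[
\omega(x)=\min_{\lambda\in\Pi}\big(-\re\lambda(x)\big),\qquad M_n=\max_{0\le k\le n}\ \max_{\lambda\in\Pi}\ \re\lambda(S_k)=-\min_{0\le k\le n}\omega(S_k).
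\]
The function $\omega$ is Lipschitz and superadditive, and $\cC=\{\omega>0\}$.

For $\lambda\in\Pi$, the sequence $s_k=\re\lambda(S_k)$ is a nondegenerate centered walk on $\R$ with bounded steps. We shall use three classical bounds for it. For $n\ge 1$, $t\ge1$ and every interval $I$ of length $t$,
\begin{equation}\label{eq:1d}
\P(s_n\in I)\le\frac{Ct}{\sqrt n},\qquad
\P\Big(\max_{k\le n}s_k\le t\Big)\le\frac{Ct}{\sqrt n},\qquad
\P\Big(\max_{k\le n}|s_k|\le t\Big)\le Ce^{-cn/t^2}.
\end{equation}

\begin{lemma}\label{lem:quotient}
For each $\lambda\in\Pi$ there is a continuous homomorphism $\rho_\lambda:G\to\Aff(\C)$ such that $\rho_\lambda(g)$ has linear part $e^{\lambda(\pi(g))}$ and the elements of $\rho_\lambda(\supp\mu)$ do not all commute. If $\cC\ne\emptyset$, then $\rho_\lambda(H)$ fixes $0$.
\end{lemma}

\begin{proof}
By Lie's theorem, there is a nonzero linear form $\beta:\fn\to\C$ which vanishes on $[\fn,\fn]$ and satisfies $\beta([X,Y])=\lambda(X)\beta(Y)$ for $X\in\fh$ and $Y\in\fn$. As $\lambda\neq0$, it vanishes on $\fh\cap\fn$, and we extend it to $\fg$ by zero on $\fh$. Then
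\[
\beta([X,Y])=\lambda(X)\beta(Y)-\lambda(Y)\beta(X),\qquad X,Y\in\fg .
\]
Hence $(\lambda,\beta)$ is a homomorphism from $\fg$ to the Lie algebra of $\Aff(\C)$. It integrates to a homomorphism $\rho_\lambda$, whose image contains a nontrivial translation. Since $\beta(\fh)=0$, the last assertion holds.

By \ref{A1} and \ref{A3}, some element of $\rho_\lambda(\supp\mu)$ has linear part different from $1$, and so has a unique fixed point. If all elements of $\rho_\lambda(\supp\mu)$ commuted, they would all fix this point. By \ref{A3} so would $\rho_\lambda(G)$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:anti}
For each $\lambda\in\Pi$ and $R>0$ there are $c,C>0$ such that, for all $n\ge1$, $h\ge0$ and $u\in\C$,
\[
\P\Big(|\rho_\lambda(R_n)u|\le R,\ \max_{k\le n}\re\lambda(S_k)\ge h\Big)\le Ce^{-ch}.
\]
\end{lemma}

\begin{proof}
Write $\gamma_k=\rho_\lambda(g_k)$ and $s_k=\re\lambda(S_k)$, and let $\kappa$ be a bound for the steps of $(s_k)$. The maps $\gamma_{2i-1}\gamma_{2i}$ and $\gamma_{2i}\gamma_{2i-1}$ have the same linear part. Let $\Delta_i$ be the modulus of the difference of their translation parts. By \ref{A2} and Lemma \ref{lem:quotient}, there are $0<c_0<C_0$ such that $\Delta_i\le C_0$ and $q:=\P(\Delta_i\ge c_0)>0$. Call the index $i$ \emph{good} if $\Delta_i\ge c_0$.

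Let $\mathcal G$ be generated by the unordered pairs $\{\gamma_{2i-1},\gamma_{2i}\}$ with $2i\le n$, together with $\gamma_n$ if $n$ is odd. Given $\mathcal G$, the orders within the pairs are independent and uniform. They do not affect the linear parts of the products at even times. Thus, given $\mathcal G$, the variable $\rho_\lambda(R_n)u$ has the law of
\begin{equation}\label{eq:signs}
w_0+\frac12\sum_{2i\le n}\epsilon_iw_i,\qquad |w_i|=e^{s_{2i-2}}\Delta_i\quad(i\ge1),
\end{equation}
where the $w_i$ are $\mathcal G$-measurable and the $\epsilon_i$ are independent fair signs.

Choose $L\ge3\kappa$ so large that
\begin{equation}\label{eq:lacunary}
c_0e^{lL}-C_0e^{2\kappa}\sum_{1\le l'<l}e^{l'L}>2R\qquad\text{for all }l\ge1 .
\end{equation}
We may assume $h\ge2L$, and we put $J=\lfloor h/L\rfloor-1$. Let $\sigma_l$ be the first index $i$ with $s_{2i-2}\ge lL$. These indices are almost surely finite and strictly increasing, and $s_{2\sigma_l-2}\in[lL,lL+2\kappa)$. If $\max_{k\le n}s_k\ge h$, then $2\sigma_J\le n$, and the latter event belongs to $\mathcal G$.

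By the strong Markov property, the events $\{\sigma_l\text{ is good}\}$ are independent with probability $q$. So, outside an event of probability at most $e^{-cJ}$, at least $qJ/2$ of the indices $\sigma_1,\dots,\sigma_J$ are good. Condition on $\mathcal G$ and on the signs of all other indices. By \eqref{eq:lacunary}, two different choices of the remaining signs give values of \eqref{eq:signs} at distance greater than $2R$. At most one choice gives a value of modulus at most $R$. The probability in the lemma is therefore at most $e^{-cJ}+2^{-qJ/2}$.
\end{proof}

\subsection{The walk killed outside the cone}
In the rest of this section $\cC\neq\emptyset$. For $x\in\fa$ let
\[
\tau_x=\inf\{k\ge0:\ x+S_k\notin\cC\}.
\]
We write $x\preceq x'$ if $x'-x\in\overline\cC$. In that case $\tau_x\le\tau_{x'}$. Fix $x_0\in\cC$ such that $\omega(x_0)\ge1$ and $x\preceq x_0$ whenever $|x|\le1$. Then
\begin{equation}\label{eq:Mtau}
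\{M_n<h\}\subset\{\tau_{hx_0}>n\},\qquad \{\tau_x>n\}\subset\{M_n\le C|x|\}.
\end{equation}

The following theorem is classical for $r=1$. For general convex cones it is proved in \cite{DW15,DW19}. We have absorbed a constant into $V$.

\begin{theorem}[\cite{DW15,DW19}]\label{thm:DW}
There are a function $V:\fa\to[0,\infty)$, vanishing outside $\cC$, and a probability measure $\varpi$ on $\cC$ with a positive density, such that for every $x\in\fa$,
\[
n^{p/2}\,\P\big(S_n/\sqrt n\in\cdot\,,\ \tau_x>n\big)\longrightarrow V(x)\,\varpi\qquad\text{weakly}.
\]
Moreover, $h^{-p}V(hx_0)$ has a positive finite limit as $h\to\infty$.
\end{theorem}

The function $V$ is nondecreasing for the order $\preceq$. Monotonicity also gives a bound which is uniform in the starting point.

\begin{lemma}\label{lem:uniform}
For all $x\in\fa$ and $n\ge0$, we have $\P(\tau_x>n)\le C(1+|x|)^p(1+n)^{-p/2}$.
\end{lemma}

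\begin{proof}
Fix $x_1$ with $V(x_1)>0$. Let $L$ be a large integer and $|x|\le L$. By Theorem \ref{thm:DW}, the event $\{\tau_{x_1}>L^2,\ S_{L^2}\in Lx_0+\cC\}$ has probability at least $cL^{-p}$. On this event $x\preceq x_1+S_{L^2}$. The Markov property gives
\[
cL^{-p}\,\P(\tau_x>n)\le\P(\tau_{x_1}>L^2+n)\le C(1+n)^{-p/2}. \qedhere
\]
\end{proof}

We next show that the killed walk is close to the barrier only at the beginning of its path. For $1\le j\le n$, consider the event
\[
\cR_{j,n}=\big\{\omega(S_k)\le k^{1/8}\ \text{ for some }k\in[j,n]\big\}.
\]

\begin{lemma}\label{lem:repulsion}
For all $L\ge1$, $|x|\le L$ and $1\le j\le n$,
\[
\P(\tau_x>n,\ \cR_{j,n})\le CL^{2p+1}j^{-1/48}\,n^{-p/2}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1}. For $m\ge1$, let $\sigma$ be the first time $k>m/2$ with $\omega(S_k)\le m^{1/8}$, and put $F_m=\{\sigma\le m<\tau_x\}$. We claim that
\begin{equation}\label{eq:block}
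\P(F_m)\le CL^{p+1}m^{-p/2-1/24}.
\end{equation}
Survival up to time $\lfloor m/2\rfloor$ has probability at most $CL^pm^{-p/2}$. We condition on the steps up to this time. On $F_m$, some $\lambda\in\Pi$ satisfies $\re\lambda(S_\sigma)\ge-m^{1/8}$, while $\re\lambda(S_k)\le CL$ for all $k\le m$.

If $\sigma\le m-m^{1/3}$, the walk $\re\lambda(S_k)$ rises by at most $CL+m^{1/8}$ during the $m^{1/3}$ steps following $\sigma$. By \eqref{eq:1d}, this has conditional probability at most $CLm^{1/8-1/6}$. If $\sigma>m-m^{1/3}$, then $\re\lambda(S_m)\in[-Cm^{1/3},CL]$. By \eqref{eq:1d}, this has conditional probability at most $CLm^{-1/6}$. This proves \eqref{eq:block}.

\textbf{Step 2}. Let $m\le n/2$. We use the Markov property at time $m$ and Lemma \ref{lem:uniform}, and we split according to whether $|S_m|$ exceeds $m^{1/2+1/(48p)}$. Hoeffding's inequality and \eqref{eq:block} give
\[
\P(F_m,\ \tau_x>n)\le Cn^{-p/2}\,\E\big[(L+|S_m|)^p;F_m\big]\le CL^{2p+1}m^{-1/48}n^{-p/2}.
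\]
For $m=n$, the same bound follows directly from \eqref{eq:block}. The event in the lemma is contained in the union of the events $F_m\cap\{\tau_x>n\}$ over the integers $m=\lfloor n2^{-i}\rfloor\ge j$, $i\geq0$. Summing over $i$ finishes the proof.
\end{proof}

\subsection{A conditioned local limit theorem on $H$}
Identify $H$ with $\fh$ by the exponential map. Choose complements $\fh_i$ of $\fh^{i+1}$ in $\fh^i$, and let the dilation $\delta_t$ act on $\fh_i$ as multiplication by $t^i$. We normalize $dy$ to be the Lebesgue measure. If $y^{(i)}$ is the component of $y$ in $\fh_i$, then $1+|y|$ is comparable to $1+\max_i\|y^{(i)}\|^{1/i}$ \cite{Gui73}. The limit
\[
z*z'=\lim_{t\to\infty}\delta_{1/t}(\delta_tz\,\delta_tz')
\]
is uniform on compact sets and defines the graded group law on $\fh$.

Give the coordinates on $\fh_i$ the weight $i$. By \ref{A4}, the operator $\Phi\mapsto\E\Phi(\cdot\,\xi_1)-\Phi$ lowers the weighted degree of a polynomial by at least two. Hence
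\begin{equation}\label{eq:moments}
\E|Y_n|^q\le C_q\,n^{q/2}\qquad\text{for all }q>0 .
\end{equation}

We shall use the central and local limit theorems on $H$ in the following form. The central limit theorem is due to Cr\'epel and Raugi \cite{CR78}; see \cite{BB25} for the functional version. The local theorem, uniform in two-sided moderate deviations, is the main result of \cite{BB23}.

\begin{theorem}[\cite{CR78,BB25,BB23}]\label{thm:BB}
The process $(\delta_{1/\sqrt n}Y_{\lfloor nt\rfloor})_{t\ge0}$ converges in law to a left-invariant diffusion $(B_t)$ on $(\fh,*)$. Its generator is $\frac12\sum_{i=1}^rE_i^2+E_0$, where $E_1,\dots,E_r$ is a basis of $\fh_1$ and $E_0\in\fh_2$. The variable $B_1$ has a bounded continuous density $v$. There is $\eta_0>0$ such that, for every $\phi\in C_c(H)$,
\[
\sup_{|y|,|y'|\le n^{1/2+\eta_0}}\big|\E\phi(yY_ny')-\E\phi\big(y\,\delta_{\sqrt n}(B_1)\,y'\big)\big|=o(n^{-D/2}).
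\]
\end{theorem}

Since $dy$ is invariant on both sides, Theorem \ref{thm:BB} has two consequences. For each compact set $K\subset H$,
\begin{equation}\label{eq:L2}
\P(yY_ny'\in K)\le C_Kn^{-D/2}\qquad\text{if }|y|,|y'|\le n^{1/2+\eta_0}.
\end{equation}
For each $R>0$, uniformly in $|y|,|y'|\le R\sqrt n$,
\begin{equation}\label{eq:L1}
n^{D/2}\,\E\phi(yY_ny'^{-1})=v\big((\delta_{1/\sqrt n}y)^{-1}*\delta_{1/\sqrt n}y'\big)\int\phi\,dy+o(1).
\end{equation}

When $n$ is fixed, we realize the reversed walk as $\check R_k=g_n^{-1}\cdots g_{n-k+1}^{-1}=\check Z_k\check Y_k$ for $0\le k\le n$. Then
\begin{equation}\label{eq:reverse}
S_{n-k}=S_n+\check S_k,\qquad Y_n=Y_{n-k}\check Y_k^{-1},\qquad R_n=Z_{n-k}Y_n\check Z_k^{-1}.
\end{equation}

\begin{lemma}\label{lem:glue}
Let $1\le L\le\sqrt n$ and $|x|\le L$. If the event $E$ depends only on the first $\lceil3n/4\rceil$ steps, then
\begin{multline*}
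\P\big(E,\ |Y_n|\le L,\ x+S_k\in\cC\text{ for all }k\in[7n/8,n]\big)\\
\le CL^{p+D}n^{-(p+D)/2}\,\P(E)+Cn^{-p-D/2-1}.
\end{multline*}
In particular,
\begin{equation}\label{eq:upper}
\P(\tau_x>n,\ |Y_n|\le L)\le CL^{2p+D}n^{-p-D/2}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Put $n_1=\lceil3n/4\rceil$ and $n_2=\lfloor n/8\rfloor$, and write $Y_n=Y_{n_1}W\check Y_{n_2}^{-1}$. The three factors come from disjoint blocks of steps, and $W$ involves about $n/8$ steps.

By \eqref{eq:reverse}, the event in the lemma implies $\check\tau_{CLx_0}>n_2$. This depends only on the last block and has probability at most $CL^pn^{-p/2}$. By \eqref{eq:moments}, we have $|Y_{n_1}|+|\check Y_{n_2}|\le n^{(1+\eta_0)/2}$ outside an event whose probability is smaller than any power of $n$. Finally, the ball of radius $L$ is covered by $CL^D$ sets $y_iU$ with $|y_i|\le L$. We condition on the two outer blocks and apply \eqref{eq:L2} to $W$ for each $i$. This gives the first bound. Taking $E=\{\tau_x>n_1\}$ gives \eqref{eq:upper}.
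\end{proof}

For $1\le j\le n/2$, define the two-sided version of $\cR_{j,n}$ by
\[
\cB_{j,n}=\big\{\omega(S_k)\le\tfrac12\min(k,n-k)^{1/8}\ \text{ for some }k\in[j,n-j]\big\}.
\]

\begin{corollary}\label{cor:twosided}
For each compact set $K\subset H$ there are $C,j_0$ such that, for $j_0\le j\le n/2$, $1\le L\le n^{1/4}$ and $|x|\le L$,
\[
\P(\tau_x>n,\ Y_n\in K,\ \cB_{j,n})\le CL^{3p+D+1}j^{-1/48}\,n^{-p-D/2}.
\]
\end{corollary}

\begin{proof}
For the times $k\le n/2$, apply Lemma \ref{lem:glue} with $E=\{\tau_x>n_1\}\cap\cR_{j,n_1}$, where $n_1=\lceil3n/4\rceil$, and then Lemma \ref{lem:repulsion}. Now let $k\geq n/2$. Since $S_n$ is bounded on $\{Y_n\in K\}$, formula \eqref{eq:reverse} gives $\omega(\check S_{n-k})\le(n-k)^{1/8}$ if $j_0$ is large. It also gives $\check\tau_{x+Cx_0}>n$ and $\check Y_n\in K^{-1}$. So the same argument applies to $\check\mu$.
\end{proof}

The next lemma lifts Theorem \ref{thm:DW} from $\fa$ to $H$.

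\begin{lemma}\label{lem:meander}
There is a probability measure $\Lambda$ on $H$ such that, for every $x\in\fa$,
\[
n^{p/2}\,\P\big(\delta_{1/\sqrt n}Y_n\in\cdot\,,\ \tau_x>n\big)\longrightarrow V(x)\,\Lambda\qquad\text{weakly}.
\]
It gives positive mass to every nonempty open subset of $H\cap\pi^{-1}(\cC)$.
\end{lemma}

\begin{proof}
\textbf{Step 1}. Fix $x$ and $q>2p$. We claim that, for $k\ge1$ and $t\ge1$,
\begin{equation}\label{eq:tight}
\P\big(|Y_k|>t\sqrt k,\ \tau_x>k\big)\le Ct^{-q}k^{-p/2}.
\end{equation}
Let $k_i=\lfloor k2^{-i}\rfloor$, and let $W_i$ be the product of the $\xi_l$ with $k_{i+1}<l\le k_i$. If $|Y_k|>t\sqrt k$, then $|W_i|>c\,t\sqrt k\,2^{-i/4}$ for some $i$ with $k_i\geq 1$. By \eqref{eq:moments}, this has probability at most $Ct^{-q}2^{-iq/4}$. It is independent of the event $\{\tau_x>k_{i+1}\}$, whose probability is at most $Ck^{-p/2}2^{ip/2}$. Summing over $i$ gives \eqref{eq:tight}. In particular, the measures in the lemma form a tight family.

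\textbf{Step 2}. Let $F$ be bounded and Lipschitz on $\fh$. Let $0<\theta<1$ and $k=\lfloor\theta n\rfloor$. Apply Theorem \ref{thm:DW} to the first $k$ steps and the functional limit theorem to the others. This gives
\[
n^{p/2}\,\E\big[F(\delta_{1/\sqrt n}(Y_k^{-1}Y_n));\tau_x>n\big]\longrightarrow V(x)\Lambda^\theta(F),
\]
where
\[
\Lambda^\theta(F)=\theta^{-p/2}\int\E\big[F(B_{1-\theta});\ \sqrt\theta\,a+\pi(B_u)\in\cC\text{ for all }u\le1-\theta\big]\,\varpi(da).
\]
We have used that the minimum of $\omega$ along the Brownian path $\sqrt\theta\,a+\pi(B_u)$ is almost surely nonzero. By \eqref{eq:tight}, for each $\eta>0$ and all small $\theta$,
\[
\limsup_{n\to\infty}\,n^{p/2}\,\P(|Y_k|>\eta\sqrt n,\ \tau_x>n)\le C\eta^{-q}\theta^{(q-p)/2}.
\]
Together with tightness, this shows that replacing $Y_k^{-1}Y_n$ by $Y_n$ causes an error whose upper limit in $n$ tends to $0$ with $\theta$. So the measures converge to $V(x)\Lambda$, where $\Lambda(F)=\lim_{\theta\to0}\Lambda^\theta(F)$. The image of $\Lambda$ under $\pi$ is $\varpi$.

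\textbf{Step 3}. The Markov property at time $\lfloor n/2\rfloor$ gives, with $z'=\delta_{1/\sqrt2}z$,
\[
\Lambda(F)=2^{p/2}\int\E\big[F(z'*B_{1/2});\ \pi(z'*B_u)\in\cC\text{ for all }u\le1/2\big]\,\Lambda(dz).
\]
Let $F\ge0$ be positive at some point of $\pi^{-1}(\cC)$, and let $\pi(z')\in\cC$. We check that the integrand is positive. By the Stroock--Varadhan support theorem \cite{SV72}, it suffices to find a controlled path which starts at $z'$, stays in $\pi^{-1}(\cC)$, and ends in $\{F>0\}$ at time $1/2$. With zero control, the projection by $\pi$ does not move. By Chow's theorem, any two points of the connected open set $H\cap\pi^{-1}(\cC)$ are joined inside it by a horizontal curve. We use zero control until just before time $1/2$, and then follow such a curve so quickly that the drift $E_0$ is negligible.
\end{proof}

\begin{proposition}\label{prop:CLLT}
There is $c_*>0$ such that, for all $x\in\fa$ and $\phi\in C_c(H)$,
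\[
\lim_{n\to\infty}n^{p+D/2}\,\E\big[\phi(Y_n);\tau_x>n\big]=c_*V(x)\int_H\phi(y)\,\check V(x+\pi(y))\,dy .
\]
\end{proposition}

\begin{proof}
We may assume $\phi\ge0$. Denote by $T_n$ the expression under the limit. For $0<\ee\le1/4$, put
\[
t=(1-\ee)/2,\qquad m=\lfloor tn\rfloor,\qquad \ell=n-2m,\qquad Y_n=Y_mW\check Y_m^{-1}.
\]
The middle factor $W$ has the law of $Y_\ell$. Let $Q$ be the event that $x+S_k\in\cC$ for all $k\in[n-m,n]$, and set
\[
T_n^\ee=n^{p+D/2}\,\E\big[\phi(Y_n);\ \tau_x>m,\ Q\big].
\]
Thus $T_n^\ee$ is obtained from $T_n$ by removing the killing in the middle block.

\textbf{Step 1}. We compute the limit of $T^\ee_n$. Let $a\in\fa$ and $\psi\in C_c(H)$. Condition on the outer blocks and use \eqref{eq:L1}, together with Lemma \ref{lem:meander} for $\mu$ and $\check\mu$. Large values of $Y_m$ and $\check Y_m$ are negligible by tightness, \eqref{eq:L2} and \eqref{eq:moments}. We get
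\begin{equation}\label{eq:three}
n^{p+D/2}\,\E\big[\psi(Y_n);\ \tau_x>m,\ \check\tau_a>m\big]\longrightarrow I_\ee\,V(x)\check V(a)\int\psi\,dy,
\end{equation}
where
\[
I_\ee=t^{-p}\ee^{-D/2}\iint v\big(\delta_{\sqrt{t/\ee}}\,(z^{-1}*z')\big)\,\Lambda(dz)\,\check\Lambda(dz')<\infty .
\]

Fix $\eta>0$. By a partition of unity, write $\phi$ as a finite sum of functions $\psi\ge0$ with small supports. For each of them we can choose $a^-,a^+\in\fa$ such that, for all $y\in\supp\psi$,
\[
x+\pi(y)-\eta x_0\preceq a^-\preceq x+\pi(y)\preceq a^+\preceq x+\pi(y)+\eta x_0 .
\]
On $\{Y_n\in\supp\psi\}$, formula \eqref{eq:reverse} gives $\{\check\tau_{a^-}>m\}\subset Q\subset\{\check\tau_{a^+}>m\}$. By \eqref{eq:three} and the monotonicity of $\check V$, all limit points of $T_n^\ee$ lie between the two numbers
\[
I_\ee V(x)\int\phi(y)\,\check V(x+\pi(y)\pm\eta x_0)\,dy .
\]
The function $\check V$ is locally bounded and translations are continuous in $L^1_{\rm loc}$, so we may let $\eta\to0$. Hence $T_n^\ee\to I_\ee A$, where $A=V(x)\int\phi(y)\check V(x+\pi(y))\,dy$.

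\textbf{Step 2}. We restore the killing. Lemma \ref{lem:glue} with $E=\{m<\tau_x\le n-m\}$ and Theorem \ref{thm:DW} give $T_n\le T_n^\ee$ and
\[
\limsup_{n\to\infty}\,(T_n^\ee-T_n)\le C\big(t^{-p/2}-(1-t)^{-p/2}\big)\le C\ee ,
\]
where $C$ depends on $x$ and $\phi$ but not on $\ee$. Therefore
\[
I_\ee A-C\ee\le\liminf_{n\to\infty}T_n\le\limsup_{n\to\infty}T_n\le I_\ee A .
\]
Taking one pair $(x,\phi)$ with $A>0$ shows that $I_\ee$ has a finite limit $c_*\ge0$ as $\ee\to0$. It follows that $T_n\to c_*A$ for all $x$ and $\phi$.

\textbf{Step 3}. It remains to prove that $c_*>0$. Fix $\phi\geq0$ with positive integral. Choose $x$ and $a$ such that $V(x)>0$, $\check V(a)>0$, and $a\preceq x+\pi(y)$ for all $y\in\supp\phi$. Choose $y_0,z_0\in H$ with $v(y_0)>0$ and $\omega(\pi(z_0))=2$. For small $\ee$, there are bounded open neighborhoods $O$ of $z_0$ and $O'$ of $z_0*\delta_{\sqrt\ee}\,y_0$ on which $\omega\circ\pi>1$, and such that
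\[
v\big(\delta_{1/\sqrt\ee}(z^{-1}*z')\big)\ge v(y_0)/2\qquad\text{for }z\in O,\ z'\in O' .
\]
By Lemma \ref{lem:meander}, the event
\[
\mathcal O=\big\{\tau_x>m,\ \check\tau_a>m,\ \delta_{1/\sqrt n}Y_m\in O,\ \delta_{1/\sqrt n}\check Y_m\in O'\big\}
\]
has probability at least $c_\ee n^{-p}$ for large $n$. Condition on the outer blocks, and suppose that $\mathcal O$ holds. By \eqref{eq:L1}, the conditional expectation of $\phi(Y_n)$ is at least $c_1\ell^{-D/2}$ for large $n$, where $c_1>0$ does not depend on $\ee$.

Suppose in addition that $\phi(Y_n)>0$ and $\tau_x\le n$. The exit then occurs in the middle block, and both $\omega(x+S_m)$ and $\omega(x+S_{n-m})$ are at least $\sqrt n-C$. So the walk oscillates by at least $c\sqrt n$ within one of the two halves of the middle block. By Kolmogorov's inequality, this has probability at most $C\ee$. We condition also on that half and apply \eqref{eq:L2} to the other half, discarding a negligible event by \eqref{eq:moments}. The conditional expectation of $\phi(Y_n)\mathbf 1_{\{\tau_x\le n\}}$ is thus at most $C\ee\ell^{-D/2}$ for large $n$, with $C$ independent of $\ee$. If $C\ee<c_1/2$, we obtain $\liminf_nT_n>0$.
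\end{proof}

\section{Proof of the main results}\label{sec:proofs}

Theorem \ref{thm:empty} follows at once from Lemma \ref{lem:anti}. For the other two theorems we proceed in two stages. We first show that the paths which go far outside $\cC$ contribute little, uniformly in $n$. We then compute the limit for the walk killed outside a fixed translate of $\cC$, and move the barrier to infinity.

\subsection{High excursions}
If $R_n$ belongs to a compact set $K\subset G$, then $\rho_\lambda(R_n)0$ is bounded for each $\lambda\in\Pi$. Lemma \ref{lem:anti} therefore gives
\begin{equation}\label{eq:crude}
\P(R_n\in K,\ M_n\ge h)\le Ce^{-ch}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:empty}]
Since $\cC=\emptyset$, Gordan's theorem provides numbers $t_\lambda\ge0$, not all zero, with $\sum_{\lambda\in\Pi}t_\lambda\re\lambda=0$. Choose $\lambda$ with $t_\lambda>0$. If $M_n<h$, then $|\re\lambda(S_k)|\le Ch$ for all $k\le n$. By \eqref{eq:1d} and \eqref{eq:crude},
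\[
\P(R_n\in K)\le Ce^{-ch}+Ce^{-cn/h^2}\qquad\text{for }h\geq1.
\]
Take $h=n^{1/3}$.
\end{proof}

From now on $\cC\neq\emptyset$. The bound \eqref{eq:crude} has to be combined with the polynomial cost of survival.

\begin{proposition}\label{prop:high}
Let $K\subset G$ and $K'\subset N$ be compact. There is $C>0$ such that, for all large $h$,
\begin{align}
\limsup_{n\to\infty}\ n^{p+D/2}\,\P(R_n\in K,\ \tau_{hx_0}\le n)&\le C/h,\label{eq:highG}\\
\limsup_{n\to\infty}\ \sup_{z\in N}\ n^{p/2}\,\P(R_n\cdot z\in K',\ \tau_{hx_0}\le n)&\le C/h.\label{eq:highN}
\end{align}
\end{proposition}

\begin{proof}
Put $\zeta=48(3p+D+2)$ and $\theta=1/(4\zeta)$. By \eqref{eq:Mtau}, the event $\{\tau_{hx_0}\le n\}$ implies $M_n\ge h$. By \eqref{eq:crude}, the range $M_n\ge n^\theta$ is negligible. After a dyadic decomposition, \eqref{eq:highG} is reduced to the bound
\begin{equation}\label{eq:dyadic}
\P(E_h)\le Ch^{-1}n^{-p-D/2},\qquad E_h=\{R_n\in K,\ h\le M_n<2h\},
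\end{equation}
for $h_0\le h\le n^\theta$ and large $n$.

Let $j=\lceil h^\zeta\rceil$, so that $j\le n^{1/4}+1$. On $E_h$ we have $\tau_{2hx_0}>n$, and $Y_n$ lies in a fixed compact set. By Corollary \ref{cor:twosided} and the choice of $\zeta$, the event $E_h\cap\cB_{j,n}$ satisfies the bound in \eqref{eq:dyadic}. Outside $\cB_{j,n}$ we have $\omega(S_k)>0$ for all $k\in[j,n-j]$. So the maximum $M_n$ is attained at a time $k<j$ or at a time $k>n-j$.

Consider the first case. On $E_h$, the last $n-j$ steps satisfy
\[
|Y_j^{-1}Y_n|\le Cj,\qquad Cjx_0+S_k-S_j\in\cC\quad\text{for all }k\in[j,n].
\]
By \eqref{eq:upper}, this has probability at most $Cj^{2p+D}n^{-p-D/2}$. Condition on these steps, and apply Lemma \ref{lem:anti} to the first $j$ steps, for each $\lambda\in\Pi$, with $u=\rho_\lambda(g_{j+1}\cdots g_n)0$. The first case has probability at most
\[
Ce^{-ch}j^{2p+D}n^{-p-D/2}\le Ch^{-1}n^{-p-D/2}.
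\]
In the second case, $\check R_n=R_n^{-1}\in K^{-1}$. By \eqref{eq:reverse}, we also have $\check M_j\ge h-C$ and $\check M_n\le2h+C$. The same argument applies to $\check\mu$, and \eqref{eq:dyadic} follows.

For \eqref{eq:highN}, note that $\rho_\lambda(R_nz)0=\rho_\lambda(R_n\cdot z)0$, because $\rho_\lambda(H)$ fixes $0$. This point is bounded when $R_n\cdot z\in K'$. Lemma \ref{lem:anti} is uniform in $u$, so the range $M_n\ge n^\theta$ is again negligible, uniformly in $z$. For $h\le M_n<2h$, we repeat the argument above with $\cR_{j,n}$ in place of $\cB_{j,n}$, using Lemma \ref{lem:repulsion} in place of Corollary \ref{cor:twosided}. Only the first case occurs. The last $n-j$ steps now cost $Cj^pn^{-p/2}$ by Lemma \ref{lem:uniform}, and we take $u=\rho_\lambda(g_{j+1}\cdots g_nz)0$.
\end{proof}

\subsection{The affine recursion}
We need three elementary bounds in $N$. On the generalized weight space of a root $\lambda$, the operator $\Ad(y)$ is $e^{\lambda(\pi(y))}$ times a unipotent matrix which is polynomial in $y\in H$. Hence
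\begin{equation}\label{eq:Ad}
\|yby^{-1}\|\le C(1+|y|)^C\max\big\{e^{-\omega(\pi(y))},e^{-s\,\omega(\pi(y))}\big\}\,\|b\| .
\end{equation}
Realizing $N$ by unipotent matrices, we also get, with $\Sigma=\sum_i\|z_i\|$,
\begin{equation}\label{eq:BCH}
\|z_1\cdots z_k\|\le C\Sigma(1+\Sigma)^C,\qquad \|zbz^{-1}\|\le C(1+\|z\|)^C\|b\|,
\end{equation}
where $C$ does not depend on $k$. Together with \eqref{eq:ZY} and \eqref{eq:Mtau}, these bounds give
\begin{equation}\label{eq:Zj}
\|Z_j\|\le Cj^Ce^{C|x|}\qquad\text{on }\{\tau_x>j\}.
\end{equation}

For $x\in\fa$ and $j\ge1$, define a finite measure on $N$ by
\[
\nu_{x,j}(f)=\E\big[f(Z_j)\,V(x+S_j);\ \tau_x>j\big].
\]

\begin{lemma}\label{lem:nux}
As $j\to\infty$, the measures $\nu_{x,j}$ converge weakly to a measure $\nu_x$. All these measures have mass $V(x)$, and $\nu_x\le\nu_{x'}$ if $x\preceq x'$. For $f\in C_c(N)$,
\begin{equation}\label{eq:nux}
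n^{p/2}\,\E\big[f(R_n\cdot z);\tau_x>n\big]\longrightarrow\nu_x(f),
\end{equation}
uniformly for $z$ in compact sets.
\end{lemma}

\begin{proof}
The Markov property, Theorem \ref{thm:DW} and Lemma \ref{lem:uniform} give
\[
n^{p/2}\,\E[f(Z_j);\tau_x>n]\longrightarrow\nu_{x,j}(f)
\]
for every bounded measurable $f$. In particular, $\nu_{x,j}$ has mass $V(x)$.

Let $z$ stay in a compact set. Outside $\cR_{j,n}$, the bounds \eqref{eq:Ad} and \eqref{eq:BCH} yield
\begin{equation}\label{eq:tailZ}
\big\|Z_j^{-1}(R_n\cdot z)\big\|=\Big\|\prod_{k=j+1}^nY_{k-1}b_kY_{k-1}^{-1}\cdot Y_nzY_n^{-1}\Big\|\le C\sum_{k\ge j}k^Ce^{-k^{1/8}},
\end{equation}
which tends to $0$ as $j\to\infty$. By Lemma \ref{lem:repulsion} and the uniform continuity of $f\in C_c(N)$,
\[
\lim_{j\to\infty}\ \limsup_{n\to\infty}\ \sup_z\ \Big|n^{p/2}\,\E\big[f(R_n\cdot z);\tau_x>n\big]-\nu_{x,j}(f)\Big|=0 .
\]
So $\nu_{x,j}(f)$ converges to a limit $\nu_x(f)$, and \eqref{eq:nux} holds.

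By \eqref{eq:Zj} and \eqref{eq:tailZ}, on $\{\tau_x>n\}\setminus\cR_{j,n}$ the point $R_n\cdot z$ stays in a compact set which does not depend on $n$. By Lemma \ref{lem:repulsion}, no mass is lost in \eqref{eq:nux}. Hence $\nu_x$ has mass $V(x)$, and the convergence of $\nu_{x,j}$ is weak. The monotonicity in $x$ follows from \eqref{eq:nux}.
\end{proof}

We can now define $\nu$ as the increasing limit
\begin{equation}\label{eq:nu}
\nu=\lim_{h\to\infty}\nu_{hx_0}.
\end{equation}
By monotonicity, we also have $\nu_{hx_0+a}\uparrow\nu$ for every $a\in\fa$.

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
(1) By \eqref{eq:highN} and Lemma \ref{lem:nux}, the measure $\nu$ is finite on compact sets, and $n^{p/2}\E f(R_n\cdot z)\to\nu(f)$ uniformly for $z$ in compact sets. It is nonzero because $V(hx_0)>0$ for large $h$. By \ref{A2}, the function $Pf(z)=\E f(g_1\cdot z)$ belongs to $C_c(N)$. Passing to the limit in $\E f(X^z_{n+1})=\E Pf(X_n^z)$ gives $\nu(f)=\nu(Pf)$.

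(2) Write $N_t=\{b\in N:\|b\|\le t\}$. Take $x=hx_0$ and $j=\lceil h^\zeta\rceil$, with $\zeta$ as in the proof of Proposition \ref{prop:high}. On $\{\tau_x>n\}\setminus\cR_{j,n}$ we have $Z_n\in N_{e^{Ch}}$, by \eqref{eq:Zj} and \eqref{eq:tailZ}. Lemmas \ref{lem:repulsion} and \ref{lem:nux} give, for large $h$,
\[
\nu(N_{e^{Ch}})\ge V(hx_0)-Ch^{2p+1}j^{-1/48}\ge ch^p .
\]

For the upper bound, fix $x$ with $V(x)>0$. If $j$ is fixed and large, Theorem \ref{thm:DW} and Lemma \ref{lem:repulsion} show that the event
\[
E_n=\{\tau_x>n,\ \omega(S_n)\ge\sqrt n\}\setminus\cR_{j,n}
\]
has probability at least $cn^{-p/2}$ for large $n$. On $E_n$ the variable $Z_n$ is bounded, and by \eqref{eq:Ad} conjugation by $Y_n$ contracts $\|\cdot\|$ by a factor at most $e^{-\sqrt n/2}$. Thus $R_n$ maps $N_{e^{\sqrt n/2}}$ into a fixed ball $N_{t_0}$. For any invariant Radon measure $\nu'$, we obtain
\[
\nu'(N_{t_0})=\E\,\nu'(R_n^{-1}\cdot N_{t_0})\ge cn^{-p/2}\,\nu'(N_{e^{\sqrt n/2}}).
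\]
This is the required bound.

(3) If $p>2$, apply (1) and the Borel--Cantelli lemma. Suppose that $p\le2$, and let $O$ be a bounded open set with $\nu(O)>0$. Put
\[
\mathcal N_n=\sum_{k=1}^n\mathbf 1_O(X_k^z),\qquad u_n=\sum_{k=1}^nk^{-p/2}.
\]
Then $u_n\to\infty$. By (1), we have $\liminf_n\E\mathcal N_n/u_n\ge\nu(O)$. Also by (1), there is $C_1$ such that $\P(X_k^{z'}\in O)\le C_1k^{-p/2}$ for all $z'\in O$ and $k\geq1$. The Markov property gives $\E\mathcal N_n^2\le(1+2C_1u_n)\,\E\mathcal N_n$. By the Kochen--Stone lemma \cite{KS64}, the chain visits $O$ infinitely often with probability at least $\nu(O)/(2C_1)$. This bound does not depend on $z$, so the probability equals $1$ by L\'evy's zero--one law.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LLT}}
Let $\nu$ be given by \eqref{eq:nu}, and let $\check\nu$ be the corresponding measure for $\check\mu$. Fix a nonnegative function $f\in C_c(G)$, and let $K$ be the projection of its support to $H$.

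\textbf{Step 1}. We fix $x\in\cC$ and discard the $N$-components of the middle steps. By \eqref{eq:reverse}, we have $R_n=Z_{n-j}Y_n\check Z_j^{-1}$. Put
\[
R_{n,j}=Z_jY_n\check Z_j^{-1}.
\]
Both $f(R_n)$ and $f(R_{n,j})$ vanish unless $Y_n\in K$. In that case $|Y_k|\le C(1+\min(k,n-k))$ for all $k\le n$. Hence, on $\{Y_n\in K\}\setminus\cB_{j,n}$, the bounds \eqref{eq:Ad} and \eqref{eq:BCH} give
\[
\|Z_j^{-1}Z_{n-j}\|\le C\sum_{k\ge j}k^Ce^{-k^{1/8}/2}.
\]
This decreases faster than any power of $j$. If moreover $\tau_x>n$, then \eqref{eq:BCH} and \eqref{eq:Zj} show that
\[
R_nR_{n,j}^{-1}=Z_j\,(Z_j^{-1}Z_{n-j})\,Z_j^{-1}
\]
tends to the identity as $j\to\infty$, uniformly in $n$ and in the path. The uniform continuity of $f$, the bound \eqref{eq:upper} and Corollary \ref{cor:twosided} now give
\begin{equation}\label{eq:replace}
\lim_{j\to\infty}\ \limsup_{n\to\infty}\ n^{p+D/2}\,\E\big[\,|f(R_n)-f(R_{n,j})|\,;\tau_x>n\big]=0 .
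\end{equation}

\textbf{Step 2}. Fix $j$, and condition on the first $j$ and the last $j$ steps. Write $Y_n=Y_jW\check Y_j^{-1}$, where $W$ has the law of $Y_{n-2j}$. The event $\{\tau_x>n\}$ is the intersection of three events:
\begin{itemize}
\item $\tau_x>j$;
\item the middle block, started from $x+S_j$, stays in $\cC$;
\item $x+\pi(Y_n)+\check S_k\in\cC$ for $0\le k\le j$.
\end{itemize}
Consider the product of $f(R_{n,j})$ and the indicator of the third event as a function of $W$. It is bounded, compactly supported, and continuous outside a Lebesgue null set. The limit measure in Proposition \ref{prop:CLLT} is absolutely continuous, so the proposition applies to this function.

In the resulting integral we substitute $y=Y_jW\check Y_j^{-1}$. This preserves the Haar measure, and $x+S_j+\pi(W)=x+\pi(y)+\check S_j$. We then integrate over the two outer blocks, which are independent. Dominated convergence is justified by \eqref{eq:upper}. The result is
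\[
\lim_{n\to\infty}n^{p+D/2}\,\E\big[f(R_{n,j});\tau_x>n\big]
=c_*\int_K\iint f(zyw^{-1})\,\nu_{x,j}(dz)\,\check\nu_{x+\pi(y),j}(dw)\,dy .
\]
For each $y$, the integrand is bounded and continuous in $(z,w)$. The masses $V(x)\check V(x+\pi(y))$ are bounded for $y\in K$. By Lemma \ref{lem:nux} we may let $j\to\infty$, and \eqref{eq:replace} gives
\begin{equation}\label{eq:killed}
\lim_{n\to\infty}n^{p+D/2}\,\E\big[f(R_n);\tau_x>n\big]
=c_*\int_H\iint f(zyw^{-1})\,\nu_x(dz)\,\check\nu_{x+\pi(y)}(dw)\,dy .
\end{equation}

\textbf{Step 3}. Take $x=hx_0$, and call $m_h(f)$ the right-hand side of \eqref{eq:killed}. By monotone convergence, $m_h(f)$ increases as $h\to\infty$ to the right-hand side of \eqref{eq:main}, which we call $m(f)$. By \eqref{eq:highG} and \eqref{eq:killed}, for all large $h$,
\[
m_h(f)\le\liminf_{n\to\infty}n^{p+D/2}\,\E f(R_n)\le\limsup_{n\to\infty}n^{p+D/2}\,\E f(R_n)\le m_h(f)+C/h .
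\]
Hence $m(f)$ is finite, and \eqref{eq:main} holds. The measure $m$ is nonzero because $c_*>0$ and both $\nu$ and $\check\nu$ are nonzero. \qed

\end{document}
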